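\documentclass[11pt,notitlepage]{article}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\vs}[1]{\langle #1 \rangle}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\Ld}{\operatorname{Ld}}
\newcommand{\RR}{\mathcal{L}}

\begin{document}

\title{On the product of vector spaces in a division algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $D$ be a division algebra over an algebraically closed field $K$, and let $A,B \subset D$ be subspaces of dimensions $r,s$ whose products span a space of dimension $r+s-1+\gamma$. We prove that if $r>(\gamma+1)(2\gamma+1)$, then a translate of $B$ generates a commutative field of transcendence degree at most one. This threshold is optimal up to a factor 4. It yields a Freiman-type theorem with no commutativity assumption: if also $r,s\ge\gamma+3$, then $A$ and $B$ are translates of large subspaces of Riemann-Roch spaces on a curve of genus at most $\gamma$. Over an arbitrary field we prove a similar dichotomy, which shows that the lower transcendence degree of a domain is never strictly between 1 and 2.
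\end{abstract}

\section{Introduction}

Let $K$ be a field and let $D$ be a division algebra over $K$, that is, a division ring of any dimension containing $K$ in its center. Unless stated otherwise, a \textit{subspace} is a nonzero finite-dimensional $K$-subspace of $D$, and dimensions are taken over $K$. For subspaces $A,B$, we write $\vs{AB}$ for the span of the products $ab$ with $a\in A$, $b\in B$.

When $D$ is commutative and its algebraic elements are separable, Eliahou, Kervaire and Lecouvey \cite{EKL} found the least possible value of $\dim\vs{AB}$ in terms of $r=\dim A$ and $s=\dim B$. If $K$ is algebraically closed, this value is $r+s-1$, and the same lower bound holds for every $D$. We call
$$
\gamma(A,B)=\dim\vs{AB}-(r+s-1)
$$
the \textit{excess} of the pair. Which pairs have small excess? In a field, Riemann-Roch spaces on curves of small genus do. Does noncommutative multiplication allow anything else?

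To state the answer, choose a nonzero $b\in B$ and let $D_B$ be the division subalgebra generated by $Bb^{-1}$. It does not depend on $b$. We say that $B$ \textit{lies on a curve} if $D_B$ is finite-dimensional either over $K$, or over a rational function field $K(t)$ contained in the center of $D_B$. The notion is left-right symmetric, since $Bb^{-1}$ and $b^{-1}B$ are conjugate. If $K$ is algebraically closed, then by Tsen's theorem it just means that $D_B$ is a \textit{commutative field of transcendence degree at most one}.

\begin{theorem}\label{main} Let $D$ be a division algebra over an algebraically closed field $K$. Let $A,B$ be subspaces of dimensions $r,s$ and excess $\gamma$. If $B$ does not lie on a curve, then
$$
r\le(\gamma+1)(2\gamma+1).
$$
In particular, $\dim\vs{AB} > r+s-2+\sqrt{r/2}$.
\end{theorem}

Polynomials in two variables show that the right-hand side cannot be made smaller than $(\gamma+1)(\gamma+2)/2$. (See Example~\ref{plane}.) From Theorem~\ref{main} we derive the structure of pairs with small excess. As usual, $\RR(G)$ denotes the Riemann-Roch space of a divisor $G$.

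\begin{theorem}\label{inverse} Let $D$ be a division algebra over an algebraically closed field $K$. Let $A,B$ be subspaces of dimensions $r,s$ and excess $\gamma$, with
$$
\min\{r,s\}\ge\gamma+3,\qquad \max\{r,s\}>(\gamma+1)(2\gamma+1).
$$
Let $a\in A$ and $b\in B$ be nonzero. Then $a^{-1}A$ and $Bb^{-1}$ generate the same division subalgebra $F$, which is a commutative function field in one variable of genus $g\le\gamma$. Moreover, each of $a^{-1}A$ and $Bb^{-1}$ has codimension at most $\gamma-g$ in a Riemann-Roch space of $F$.
\end{theorem}

The dichotomy behind these results needs no hypothesis on $K$.

\begin{theorem}\label{gap} Let $D$ be a division algebra over any field $K$, and let $B$ be a subspace which does not lie on a curve. Then every subspace $A$ satisfies
$$
\dim\vs{AB}\ge\dim A+\sqrt{\dim A}.
$$
\end{theorem}

Section~\ref{links} places these statements among earlier results. Theorem~\ref{main} is proved in Sections~\ref{bounded} and~\ref{lower}, and its sharpness is discussed in Section~\ref{examples}. Section~\ref{rr} contains the proof of Theorem~\ref{inverse}, and Section~\ref{powers} treats the powers of a single subspace. In Section~\ref{arbitrary} we prove Theorem~\ref{gap} and apply it to the lower transcendence degree. The last section describes what remains open.

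\section{Links with additive number theory and ring theory}\label{links}

Freiman's $3k-4$ theorem says that a set of $k$ integers with $2k-1+\gamma$ pairwise sums, where $\gamma\le k-3$, is contained in an arithmetic progression of length $k+\gamma$. In torsion-free groups, Brailovsky and Freiman \cite{BF} described the pairs of excess zero. B\"or\"oczky, P\'alfy and Serra \cite{BPS} proved the group analogue of Theorem~\ref{main}, with a threshold of order $\gamma^6$.

For commutative fields, the case of excess zero was studied by Bachoc, Serra and Z\'emor \cite{BSZ}. Bachoc, Couvreur and Z\'emor \cite{BCZ} conjectured a linear $3k-4$ theorem, and Couvreur and Z\'emor \cite{CZ} proved it. Over an algebraically closed field, their result is Theorem~\ref{inverse} for commutative $D$ and $A=B$, without the condition on $\max\{r,s\}$. Their method uses places and divisors from the start. In a division algebra these are not available, and the main task is to show that there is a curve at all. Linear versions of the lower bounds of Kemperman and Olson in division algebras are due to Eliahou and Lecouvey \cite{EL}.

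\smallskip

The same products are studied in ring theory. The Gelfand-Kirillov dimension $\GK R$ of an algebra $R$ is the supremum, over finite-dimensional subspaces $B\ni1$, of the growth exponent of $\dim\vs{B^n}$. Bergman proved that it is never strictly between 1 and 2; see \cite{KL}. This invariant behaves badly for division algebras, and Zhang \cite{Z} introduced the \textit{lower transcendence degree} $\Ld R$ as a substitute. It is the supremum of the numbers $d>0$ for which there exist $B\ni 1$ and $c>0$ with
$$
\dim\vs{BX}\ge\dim X+c\,(\dim X)^{1-1/d}
$$
for all nonzero finite-dimensional $X\subset R$, and it is 0 if there is no such $d$. Thus $\Ld$ measures the isoperimetric profile of $R$, later studied by Gromov \cite{G} and D'Adderio \cite{DA}. Zhang proved that $\Ld R\le\GK R$. To our knowledge, it has remained open whether Bergman's gap holds for $\Ld$, and whether a division algebra with $\Ld=1$ over an algebraically closed field must be commutative. The closest work is that of Bell \cite{B}, who obtained results in this direction for a modified invariant. Corollary~\ref{ld} answers both questions positively.

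For graded domains, Artin and Stafford \cite{AS} showed that quadratic growth comes from a curve, and Smoktunowicz \cite{S} excluded all dimensions strictly between 2 and 3. For algebras generated in degree one over an algebraically closed field, we recover both facts in Section~\ref{powers}, together with a sharp bound valid in each degree.

\smallskip

Our proofs rest on submodularity, as in the isoperimetric method of Hamidoune \cite{H}, which was carried over to field extensions in \cite{BSZ}. Apart from Tsen's theorem, they need one result from ring theory.

\begin{theorem}[Small and Warfield \cite{SW}]\label{sw} A finitely generated prime $K$-algebra of Gelfand-Kirillov dimension one is a finite module over its center, and this center is a finitely generated $K$-algebra of dimension one.
\end{theorem}

For background on function fields and on Chern classes, see \cite{St} and \cite{F}.

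\section{Subspaces of bounded boundary}\label{bounded}

In this section $K$ is arbitrary. Fix a subspace $B$ of dimension $s$, and define the \textit{boundary} of a subspace $X$ by
$$
\partial X=\dim\vs{XB}-\dim X\ \ge 0,
$$
with $\partial\{0\}=0$. Replacing $B$ by $Bb^{-1}$ changes neither $\partial$ nor $D_B$, so we assume that $1\in B$. For all subspaces $X,Y$ and all nonzero $g\in D$, we have
\begin{equation}\label{submod}
\partial(gX)=\partial X,\qquad \partial(X+Y)+\partial(X\cap Y)\le\partial X+\partial Y.
\end{equation}
The inequality holds because $\vs{(X+Y)B}=\vs{XB}+\vs{YB}$, while $\vs{(X\cap Y)B}\subset\vs{XB}\cap\vs{YB}$.

\begin{proposition}\label{curve} If $\partial$ is bounded on a family of subspaces of unbounded dimension, then $B$ lies on a curve.
\end{proposition}
\begin{proof} Let $R=\bigcup_n\vs{B^n}$ be the algebra generated by $B$. If $R$ is finite-dimensional, then $D_B=R$ and we are done. Assume it is not. We shall show that $\dim\vs{B^n}=O(n)$.

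Let $\kappa$ be the least value taken by $\partial$ on subspaces of unbounded dimension. There is then an integer $k\ge1$ such that $\partial X\ge\kappa$ whenever $\dim X\ge k$. Call $X$ \textit{tight} if $\dim X\ge k$ and $\partial X=\kappa$. By (\ref{submod}), left translates of tight subspaces are tight, and
\begin{equation}\label{glue}
X,X' \text{ tight},\quad \dim(X\cap X')\ge k\quad\Longrightarrow\quad X+X'\text{ tight}.
\end{equation}
Fix $m$ such that $\dim\vs{B^m}\ge k$.

\smallskip
\textit{Step 1. There is a tight subspace $Y$ with $\vs{B^{m+1}}\subset Y\subset R$.}

Let $X$ be tight. If $C$ is a complement of $\vs{XB^{i-1}}$ in $\vs{XB^i}$, then $\vs{XB^{i+1}}=\vs{XB^i}+\vs{CB}$. Hence $\vs{XB^{m+1}}/X$ has dimension at most $\kappa(1+s+\cdots+s^m)$. So the target of the linear map
$$
X\longrightarrow\operatorname{Hom}_K\big(\vs{B^{m+1}},\ \vs{XB^{m+1}}/X\big),
$$
given by multiplication, has dimension bounded independently of $X$. Choosing $X$ large enough, we find a nonzero $u$ in the kernel. Then $X'=u^{-1}X$ is tight and contains $\vs{B^{m+1}}$.

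Put $Y=X'\cap R$. We have $\vs{YB}\subset\vs{X'B}\cap R$, so $\vs{YB}\cap X'=Y$ and $\vs{YB}/Y$ embeds in $\vs{X'B}/X'$. Thus $\partial Y\le\kappa$. Since $\dim Y\ge k$, the subspace $Y$ is tight.

\smallskip
\textit{Step 2. Each subspace $Y_j=\vs{B^jY}$ is tight.}

Assume that $Y_j$ is tight. Then $Y_{j+1}$ is the sum of $Y_j$ and the tight subspaces $bY_j$, where $b$ runs over a basis of $B$. Each intersection $Y_j\cap bY_j$ contains $b\vs{B^m}$. Adding the $bY_j$ one at a time and using (\ref{glue}), we see that $Y_{j+1}$ is tight.

Since $1\in Y\subset R$, we may now fix $l$ such that $Y\subset\vs{YB}\subset Y_l$.

\smallskip
\textit{Step 3. There are tight subspaces $Y=Z_0\subset Z_1\subset\cdots$, each a finite sum of left translates of $Y$, such that}
$$
\vs{Z_nB}\subset Z_{n+1},\qquad \dim Z_{n+1}\le\dim Z_n+\kappa\dim Y_l.
$$
Suppose that $Z_n$ has been constructed. The space $\vs{Z_nB}$ is a sum of subspaces $g\vs{YB}$ with $gY\subset Z_n$, and it contains $Z_n$ with codimension $\kappa$. Hence there are nonzero $g_1,\ldots,g_\kappa$ such that $g_iY\subset Z_n$ and $\vs{Z_nB}=Z_n+\sum_i g_i\vs{YB}$. Set
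$$
Z_{n+1}=Z_n+g_1Y_l+\cdots+g_\kappa Y_l.
$$
This is a sum of left translates of $Y$, it contains $\vs{Z_nB}$, and its dimension is as required. It is tight by (\ref{glue}), because $g_iY_l\cap Z_n\supset g_iY$.

\smallskip
As $\vs{B^n}\subset Z_n$, the domain $R$ has Gelfand-Kirillov dimension one. By Theorem~\ref{sw}, inverting the nonzero central elements of $R$ gives a domain of finite dimension over a central function field in one variable. This domain is a division algebra, so it equals $D_B$.
\end{proof}

Call a subspace $X$ \textit{closed} if $\partial X'>\partial X$ for every subspace $X'\supsetneq X$. Left translates of closed subspaces are closed.

\begin{lemma}\label{closed} Assume that $B$ does not lie on a curve.
\begin{enumerate}
\item[(i)] Every subspace $A$ is contained in a closed subspace $X$ with $\partial X\le\partial A$.
\item[(ii)] If $X$ is closed and $Z\not\subset X$ is a subspace, then $\partial(Z\cap X)\le\partial Z-1$.
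\end{enumerate}
\end{lemma}
\begin{proof} By Proposition~\ref{curve}, the subspaces $X\supset A$ with $\partial X\le\partial A$ have bounded dimension. One of largest dimension is closed, which gives (i). In (ii) we have $\partial(Z+X)\ge\partial X+1$, and we conclude with (\ref{submod}).
\end{proof}

\section{Proof of the lower bound}\label{lower}

In this section $K$ is algebraically closed. We shall use two standard facts.

First, if a subspace $X$ satisfies $gX\subset X$ or $Xg\subset X$, then $g$ is algebraic over $K$, and so $g\in K$.

Second, the excess is never negative. Indeed, the decomposable tensors in $A\otimes B$ form a closed cone of dimension $r+s-1$, which meets the kernel of $A\otimes B\to\vs{AB}$ only at the origin. Therefore
\begin{equation}\label{hopf}
\dim\vs{AB}\ge r+s-1.
\end{equation}
Away from curves, this bound improves by one for each factor of a product contained in $A$.

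\begin{proposition}\label{factors} Assume that $B$ does not lie on a curve. If $A$ contains a product $\vs{A_1A_2\cdots A_m}$ of $m$ subspaces of dimension at least $2$, then
$$
\gamma(A,B)\ge m.
$$
\end{proposition}
\begin{proof} We must show that $\partial A\ge s-1+m$. We use induction on $m$, the empty product being $K$. The case $m=0$ is (\ref{hopf}).

Let $m\ge1$. By Lemma~\ref{closed}(i), there is a closed subspace $X\supset A$ with $\partial X\le\partial A$. Choose linearly independent $a,a'\in A_1$. The subspaces $a^{-1}X$ and $a'^{-1}X$ are closed. The first is not contained in the second, since $a'a^{-1}\notin K$. By Lemma~\ref{closed}(ii), their intersection $X'$ satisfies $\partial X'\le\partial X-1$. But $X'$ contains $\vs{A_2\cdots A_m}$, so $\partial X'\ge s-2+m$ by induction.
\end{proof}

To apply this, we need to find a long product inside $A$. The next lemma provides the ratio of a geometric progression. Its proof starts from the Sidon property of 2-atoms, established for fields in \cite{BSZ}, and bounds their dimension by a Chern class computation.

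\begin{lemma}\label{ratio} Let $A,B$ be subspaces of dimensions $r,s\ge2$ and excess $\gamma$. There is an element $t\in D\setminus K$ such that
$$
\dim(A+At)\le r+2\gamma+1.
$$
\end{lemma}
\begin{proof} Let $\gamma_0\le\gamma$ be the least value of $\gamma(A,W)$ over all subspaces $W$ of dimension at least 2. Let $W$ attain this value, with $w=\dim W$ as small as possible. We first note that
\begin{equation}\label{sidon}
\dim(W\cap Wg)\le1\quad\text{for all }g\in D\setminus K.
\end{equation}
Indeed, as in (\ref{submod}), the function $W\mapsto\dim\vs{AW}-\dim W$ is submodular and invariant under right translation. If $W\cap Wg$ had dimension at least 2, it would therefore attain the value $\gamma_0$ as well. By minimality we would get $W=Wg$, whence $g\in K$.

We claim that $w\le\gamma_0+2$. Suppose not. Let $\mathcal S$ be the tautological rank 2 bundle on the Grassmannian of 2-dimensional subspaces of $A$. Multiplication gives a map of vector bundles
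$$
\varphi:\mathcal S\otimes W\longrightarrow\mathcal O\otimes\vs{AW},
$$
of ranks $2w$ and $r+w-1+\gamma_0$. Put
$$
q=(r+w-1+\gamma_0)-(2w-2)=r-w+\gamma_0+1\le r-2.
$$
Let us show that $\varphi$ has rank at most $2w-2$ at some point. This is obvious if $q\le0$. If $q\ge1$, the Thom-Porteous formula \cite[Theorem 14.4]{F} says that the class
$$
c_q^2-c_{q-1}c_{q+1},\qquad\text{where }\ \sum_i c_i=c(\mathcal S)^{-w},
$$
is supported on the set of such points. So it suffices to show that this class is nonzero.

Let $x,y$ be the Chern roots of the dual of $\mathcal S$. Then $c_i$ is the complete symmetric polynomial of degree $i$ in $w$ copies of $x$ and $w$ copies of $y$. By the Jacobi-Trudi identity, our class is the Schur polynomial $s_{(q,q)}$ in these $2w$ variables. By the Littlewood-Richardson rule, it is a combination of Schur polynomials $s_\nu(x,y)$ with nonnegative coefficients, in which $s_{(q,q)}(x,y)$ occurs. In the Chow ring of the Grassmannian, the classes $s_{(\nu_1,\nu_2)}(x,y)$ with $\nu_1\le r-2$ form a basis and the others vanish. Since $q\le r-2$, our class is nonzero.

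Thus there are independent $a,a'\in A$ with $\dim(aW+a'W)\le2w-2$. Put $\tau=a^{-1}a'\notin K$. Then there are independent $v_1,v_2\in W$ with $\tau v_1,\tau v_2\in W$. For $g=v_1^{-1}v_2\notin K$, the space $W\cap Wg$ contains the independent elements $v_2=v_1g$ and $\tau v_2=(\tau v_1)g$. This contradicts (\ref{sidon}), and the claim follows.

Finally, choose independent $v,v'\in W$ and set $t=v'v^{-1}$. Then
$$
\dim(A+At)=\dim(Av+Av')\le\dim\vs{AW}=r+w-1+\gamma_0\le r+2\gamma+1,
$$
as desired.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}] Suppose that $B$ does not lie on a curve and that $r>(\gamma+1)(2\gamma+1)$. In particular $r,s\ge2$. Let $t$ be given by Lemma~\ref{ratio}, and set
$$
T_j=\{u\in D\mid u,ut,\ldots,ut^j\in A\}.
$$
Then $T_0=A$, and $T_{j+1}$ is the kernel of the map $T_j\to(A+At)/A$ sending $u$ to the class of $ut^{j+1}$. Hence $\dim T_j\ge r-j(2\gamma+1)$, and $T_{\gamma+1}$ contains some $u\ne0$. With $P=K+Kt$, this means that $A$ contains $\vs{(uP)P^{\gamma}}$, a product of $\gamma+1$ subspaces of dimension 2. Proposition~\ref{factors} now gives $\gamma\ge\gamma+1$, a contradiction.

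The last assertion of the theorem follows from $r<2(\gamma+1)^2$.
\end{proof}

\section{Optimality and examples}\label{examples}

If $B\ni1$ lies on a curve, then $\dim\vs{B^n}=O(n)$. To see this, embed $D_B$ in a matrix algebra over $K(t)$ and take a common denominator for $B$. We use this observation to recognize subspaces which do not lie on a curve.

\begin{example}[Planes]\label{plane} Let $D=K(x,y)$, let $B=\vs{1,x,y}$ and let $A=\vs{B^n}$. Then $B$ does not lie on a curve, and
$$
\dim A=\frac{(n+1)(n+2)}{2},\qquad \partial A=n+2,\qquad\gamma(A,B)=n.
$$
Thus Proposition~\ref{factors} is sharp, the threshold in Theorem~\ref{main} is optimal up to a factor $4$, and the term $\sqrt{\dim A}$ in Theorem~\ref{gap} is optimal up to a factor $\sqrt2$. The same values occur in the quotient division algebras of the Weyl algebra, where $yx-xy=1$, and of the quantum planes, where $yx=\lambda xy$ with $\lambda\in K^*$.
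\end{example}

\begin{example}[Twisted Riemann-Roch spaces] Let $K$ be algebraically closed, let $F$ be the function field of an elliptic curve, and let $\sigma\ne1$ be a $K$-automorphism of $F$. Let $D=F(z;\sigma)$, where $zf=\sigma(f)z$. For a divisor $G$ of degree $k\ge3$, the subspace $A=\RR(G)z$ has dimension $k$, and
$$
\vs{A^2}\subset\RR(G+\sigma G)z^2.
$$
Hence $\gamma(A,A)\le1$, although $A$ generates a noncommutative algebra. So one must translate $A$ and $B$ in Theorem~\ref{inverse} to reach a commutative field.
\end{example}

\begin{example}[A progression with one more element]\label{scroll} In $K(x,y)$, the subspace $A=\vs{1,x,\ldots,x^{k-2},y}$, with $k\ge3$, has dimension $k$ and satisfies $\dim\vs{A^2}=3k-3$. Thus $k=\gamma(A,A)+2$, and $A$ does not lie on a curve.
\end{example}

\begin{example}[Quaternions] Let $K=\mathbb R$, let $D=\mathbb H(t)$ with $t$ central, and let $B=\mathbb H+\mathbb Ht$. Then $\partial\vs{B^n}=4$ for all $n\ge1$, and $D_B=D$. So, over a general field, the exceptions to Theorem~\ref{gap} need not be commutative.
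\end{example}

\section{Riemann-Roch spaces}\label{rr}

We now prove Theorem~\ref{inverse}; the field $K$ is algebraically closed. The first lemma will put $A$ and $B$ on the same curve.

\begin{lemma}\label{coset} Let $A,B$ be subspaces, with $B$ contained in a division subalgebra $E$. If $\gamma(A,B)\le\dim B-2$, then $a^{-1}A\subset E$ for every nonzero $a\in A$.
\end{lemma}
\begin{proof} Let $a_1,\ldots,a_p\in A$ be a basis of the right $E$-vector space spanned by $A$. Put $P_i=a_1E+\cdots+a_iE$, and let $\pi_i:P_i\to E$ be the last coordinate. Every subspace $Z\subset P_p$ satisfies $\dim Z=\sum_i\dim\pi_i(Z\cap P_i)$. The spaces $A_i=\pi_i(A\cap P_i)$ are nonzero, and $\pi_i(\vs{AB}\cap P_i)$ contains $\vs{A_iB}$. By (\ref{hopf}),
$$
\dim\vs{AB}\ge\sum_{i=1}^p(\dim A_i+\dim B-1)=\dim A+p\,(\dim B-1).
$$
The hypothesis forces $p=1$.
\end{proof}

What remains is a statement about curves. For $U=V$ it is contained in \cite{CZ}. As in that paper, and in Castelnuovo's classical method, we pass to a hyperplane section and finish with Clifford's theorem. We use the following case of \cite[Theorem 1.1]{EKL}. If $M\subset L$ is a separable field extension of degree $d$ with no intermediate field other than $M$ and $L$, then nonzero $M$-subspaces $U',V'\subset L$ satisfy
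\begin{equation}\label{ekl}
\dim_M\vs{U'V'}\ge\min\{d,\ \dim_MU'+\dim_MV'-1\}.
\end{equation}

\begin{proposition}\label{commutative} Let $F$ be a function field in one variable over $K$, of genus $g$. Let $U,V\subset F$ be subspaces containing $1$, of dimensions $r,s$ and excess $\gamma\le\min\{r,s\}-3$, such that $K(U)=K(V)=F$. Then $g\le\gamma$, and each of $U,V$ has codimension at most $\gamma-g$ in a Riemann-Roch space.
\end{proposition}
\begin{proof} Let $G,H$ be the least divisors with $U\subset\RR(G)$ and $V\subset\RR(H)$. Let $d,e$ be their degrees, and write $\ell(\cdot)=\dim\RR(\cdot)$.

The space $U$ maps the smooth projective curve $C$ with function field $F$ birationally onto a curve of degree $d$ in $\mathbb P^{r-1}$, where $r\ge3$. Let $M$ be the function field of the dual projective space. Let $L$ be the function field of the variety of pairs $(p,\Pi)$, where $\Pi$ is a hyperplane through the image of $p\in C$. A general hyperplane meets the image transversally in $d$ points, so $L$ is separable of degree $d$ over $M$. The triples $(p,p',\Pi)$, where $p,p'$ have distinct images lying on $\Pi$, form a projective bundle over an open subset of $C\times C$, hence an irreducible variety. The Galois group of the normal closure of $L/M$ is therefore doubly transitive, and so primitive. Thus (\ref{ekl}) applies to $M\subset L$.

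The generic hyperplane is given by an element $z\in U\otimes M$. It cuts out on $C_M$ a closed point $P$, linearly equivalent to $G$, with residue field $L$. Let $U',V'\subset L$ be the images of $U\otimes M$ and $V\otimes M$ under evaluation at $P$. The kernels of these two evaluations have dimensions at most $\ell(0)=1$ and $\ell(H-G)$. The kernel of evaluation on $\vs{UV}\otimes M$ contains $z(V\otimes M)$, of dimension $s$. Hence (\ref{ekl}) gives
\begin{equation}\label{first}
r-1+\gamma\ge\min\{d,\ r+s-2-\ell(H-G)\}.
\end{equation}
Exchanging $U$ and $V$, we also get
\begin{equation}\label{second}
s-1+\gamma\ge\min\{e,\ r+s-2-\ell(G-H)\}.
\end{equation}

By symmetry we may assume $d\ge e$, so that $\ell(H-G)\le1$. Since $\gamma\le s-3$, inequality (\ref{first}) forces $d\le r-1+\gamma$. It follows that $\ell(G-H)\le d-e+1\le r+\gamma-e$. If we had $e\ge s+\gamma$, the second term in (\ref{second}) would be at least $2s-2$, and both terms would exceed $s-1+\gamma$. Therefore $e\le s-1+\gamma$.

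If $G$ were special, Clifford's theorem would give $d\ge2(r-1)>r-1+\gamma$. So $G$ is nonspecial, and the Riemann-Roch theorem yields
$$
r\le\ell(G)=d+1-g\le r+\gamma-g.
$$
In the same way, $s\le\ell(H)\le s+\gamma-g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{inverse}] Passing to the opposite algebra if necessary, we may assume $r\ge s$. Put $U=a^{-1}A$ and $V=Bb^{-1}$. These subspaces contain 1 and have excess $\gamma$. By Theorem~\ref{main}, $V$ generates a commutative field $F$, of transcendence degree exactly one since $s\ge3$. By Lemma~\ref{coset}, we have $U\subset F$. The same lemma, applied to the pair $V,U$ and the subfield $K(U)$, gives $V\subset K(U)$. Hence $K(U)=K(V)=F$, and Proposition~\ref{commutative} completes the proof.
\end{proof}

When $A=B$ we may take $a=b$. The theorem then shows that $aFa^{-1}=F$. So $A$ is determined by a curve, an automorphism of that curve, and a nearly complete linear system on it.

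\section{The powers of a subspace}\label{powers}

Proposition~\ref{factors} applies directly to powers.

\begin{theorem}\label{growth} Let $K$ be algebraically closed, let $A$ be a subspace of dimension $k$, and put $h(n)=\dim\vs{A^n}$.
\begin{enumerate}
\item[(i)] If $A$ does not lie on a curve, then for every $n\ge0$,
$$
h(n)\ge\binom{n+2}{2}+(k-3)n\ge\binom{n+2}{2}.
$$
\item[(ii)] In general, either $h(n)\ge cn^2$ for some $c>0$ and all $n$, or $A\subset Fa$, where $a\in A$ and $F$ is a commutative field of transcendence degree at most one with $aFa^{-1}=F$. In the latter case $F$ can be taken finitely generated, and $h(n)=O(n)$.
\end{enumerate}
\end{theorem}
\begin{proof} We may assume $k\ge2$. If $\vs{A^m}$ does not lie on a curve, Proposition~\ref{factors} applied to the pair $\vs{A^n},\vs{A^m}$ gives
\begin{equation}\label{step}
h(n+m)\ge h(n)+h(m)-1+n\qquad(n\ge0).
\end{equation}
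Summing these inequalities for $m=1$ gives (i). Note that $k\ge3$ in that case, because every subspace of dimension 2 lies on a curve.

For any fixed $m$, inequality (\ref{step}) implies $h(n)\ge cn^2$ for some $c>0$. To prove (ii), we may thus assume that every $\vs{A^m}$ lies on a curve. Fix a nonzero $a\in A$, let $\sigma$ be conjugation by $a$, and put $V_i=\sigma^i(Aa^{-1})$. Then $1\in V_i$ and
$$
\vs{A^n}=\vs{V_0V_1\cdots V_{n-1}}\,a^n.
$$
So $V_0,\ldots,V_{n-1}$ generate a function field $F_n$ in one variable, for each $n\ge1$.

If some $v\in V_n$ is not in $F_n$, then $F_n\cap F_nv=\{0\}$, and hence $h(n+1)\ge2h(n)$. The same inequality holds if $V_0\not\subset\sigma(F_n)$. Therefore, either $h$ grows exponentially, or there are $n,n'$ with $V_n\subset F_n$ and $V_0\subset\sigma(F_{n'})$.

In the second case put $F=F_n$. The first inclusion gives $\sigma(F)\subset F$, so $F$ contains every $V_i$. The second then shows that $\sigma(F)$ contains every $V_i$ too, whence $\sigma(F)=F$. Finally, choose a divisor $G$ with $V_0\subset\RR(G)$. Then $\vs{V_0\cdots V_{j-1}}\subset\RR(G+\sigma G+\cdots+\sigma^{j-1}G)$, so $h(j)\le j\deg G+1$ for all $j$.
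\end{proof}

Part (i) is sharp by Example~\ref{plane}. It shows that the inequality $h(n)<\binom{n+2}{2}$, for a single $n$, already makes $Aa^{-1}$ commutative.

Now let $R$ be a connected graded domain over $K$, generated by a finite-dimensional space $A$ in degree one, with $\GK R<3$. Such a domain is an Ore domain \cite{KL}, so it embeds in a division algebra, and the first alternative in (ii) is excluded. Hence $R\subset F[a;\sigma]$ and $\GK R\le2$. These are the results of \cite{AS} and \cite{S} mentioned in Section~\ref{links}.

\section{Arbitrary base fields}\label{arbitrary}

Section~\ref{lower} used the algebraic closedness of $K$ to find a geometric progression in $A$. Over a general field we build a long chain of subspaces directly.

\bigskip

\begin{proof}[Proof of Theorem~\ref{gap}] We keep the notation of Section~\ref{bounded}, with $1\in B$. Every subspace $Y$ has $\partial Y\ge1$. Otherwise $\vs{YB}=Y$, and $B$ would generate a finite-dimensional algebra. By Lemma~\ref{closed}(i), it suffices to prove that a closed subspace $X$, with $\kappa=\partial X$, satisfies $\dim X\le\kappa^2$.

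For a subspace $T\subset X$, put
$$
T^*=\{y\in D\mid Ty\subset X\}.
$$
This is the intersection of the closed subspaces $t^{-1}X$, where $t$ runs over a basis of $T$, and it contains 1. By Lemma~\ref{closed}(ii), intersecting a subspace with a closed one either leaves it unchanged or lowers its boundary. Consequently,
\begin{equation}\label{star}
\partial T^*\le\kappa,\qquad\text{and}\qquad \partial T^*<\partial Z\ \text{ for every subspace } Z\supsetneq T^*.
\end{equation}

We define a chain $X=T_0\supsetneq T_1\supsetneq\cdots$ as follows. Suppose $T_j\ne\{0\}$. Since $\partial T_j^*\ge1$, we may choose $w_j\in\vs{T_j^*B}\setminus T_j^*$. Set
$$
T_{j+1}=\{t\in T_j\mid tw_j\in X\}.
$$
As $w_j\notin T_j^*$, we have $T_{j+1}\ne T_j$. As $T_jw_j\subset\vs{XB}$, the codimension of $T_{j+1}$ in $T_j$ is at most $\kappa$. So the chain ends with $T_m=\{0\}$ for some $m$, and $\dim X\le m\kappa$.

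For $j\le m-2$, the space $T_{j+1}^*$ contains both $T_j^*$ and $w_j$, so it is strictly larger than $T_j^*$. By (\ref{star}),
$$
1\le\partial T_0^*<\partial T_1^*<\cdots<\partial T_{m-1}^*\le\kappa.
$$
Hence $m\le\kappa$, and $\dim X\le\kappa^2$.
\end{proof}

\begin{corollary}\label{ld} Every domain $R$ which is an algebra over a field $K$ satisfies
$$
\min\{\Ld R,\,2\}=\min\{\GK R,\,2\}\in\{0,1,2\}.
$$
A division algebra $D$ has $\Ld D<2$ if and only if all its subspaces lie on curves. If $K$ is algebraically closed, this means that $D$ is a commutative field of transcendence degree at most one.
\end{corollary}
\begin{proof} We use Theorem~\ref{gap} in the opposite algebra, so that $B$ multiplies on the left.

Suppose first that $\GK R>1$. If there are nonzero $a,b\in R$ with $aR\cap bR=\{0\}$, then $B=\vs{1,a,b}$ satisfies $\dim\vs{BX}\ge2\dim X$ for all $X$, and $\Ld R=\infty$. Otherwise $R$ is an Ore domain and embeds in a division algebra. Some subspace $B\ni1$ of $R$ has powers of superlinear growth, so it does not lie on a curve. Theorem~\ref{gap} then gives $\Ld R\ge2$. In both cases $2\le\Ld R\le\GK R$, by Zhang's inequality.

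Suppose next that $\GK R\le1$. If some $B\ni1$ generates an infinite-dimensional algebra, then $\dim\vs{BX}\ge\dim X+1$ for all $X$, and $\Ld R=\GK R=1$. If none does, both invariants are 0.

For a division algebra $D$, a subspace not lying on a curve forces $\Ld D\ge2$. If all subspaces lie on curves, then $\GK D\le1$ by the observation opening Section~\ref{examples}. The last assertion follows from Tsen's theorem.
\end{proof}

\section{Two conjectures}\label{conjectures}

The quadratic threshold in Theorem~\ref{main} is necessary when $B$ is small. When both subspaces are large, the commutative theorem of \cite{CZ} suggests that a linear one should suffice. We have not been able to prove this.

\begin{conjecture} Theorem~\ref{inverse} remains true without the hypothesis on $\max\{r,s\}$.
\end{conjecture}

This would be the full $3k-4$ theorem for division algebras, and Example~\ref{scroll} shows that the remaining hypothesis could not be weakened. By Theorem~\ref{inverse}, the conjecture holds for $\gamma=0$, and for each $\gamma$ it holds for all but finitely many pairs $(r,s)$.

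Our second conjecture is that the planes of Example~\ref{plane} are extremal.

\begin{conjecture} Under the hypotheses of Theorem~\ref{main}, one has
$$
r\le\frac{(\gamma+1)(\gamma+2)}{2}.
$$
\end{conjecture}

Theorem~\ref{main} proves this for $\gamma=0$, and within a factor 4 for every $\gamma$.

\end{document}
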